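\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Os}{O^{*}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Multivalued Stochastic Differential Equations of Second Order:\\
the Elasticity Threshold for Strong Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a particle in a smooth domain of $\R^d$ which is driven by a
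nondegenerate white noise force and rebounds from the boundary with
elasticity coefficient $c\in(0,1]$. Weak solutions always exist. We prove
that, for a non-grazing initial state, a strong solution exists if and only if
$c\ge e^{-\pi/\sqrt3}$, whatever the dimension, the domain and the
coefficients. Below this threshold pathwise uniqueness fails on every time
interval, and no approximation scheme built from the driving noise converges
in probability to a solution.
\end{abstract}

\noindent\textbf{AMS Classification subjects}: Primary: 60H10;
Secondary: 34A60, 70F35.\smallskip

\noindent\textbf{Keywords or phrases}: Multivalued Stochastic Differential
Equations with Jumps; Elastic Projections; Strong Solutions; Inelastic
Collapse.

\section{Introduction}

Let $D\subset\R^d$ be a domain with smooth boundary and inner unit normal
$\n$, and let $c\in(0,1]$. For $x\in\partial D$ let $\Pi_x$ be the classical
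projection onto the half-space $\{v:\langle v,\n(x)\rangle\ge0\}$ and let
$\Pi^c_x(v)=\Pi_x(v)-c\,(v-\Pi_x(v))$ be the corresponding \emph{elastic
projection}. Our subject is the second order equation
\begin{equation}\label{eq}
X_t=x+\int_0^tV_s\,ds,\qquad
V_t=v+\int_0^tb(X_s,V_s)\,ds+\int_0^t\sigma(X_s)\,dW_s+\int_0^t\n(X_s)\,dK_s .
\end{equation}
Here $W$ is a $d$-dimensional Wiener process, $X$ stays in $\overline D$, $K$
is nondecreasing and grows only when $X\in\partial D$, and
\begin{equation}\label{law}
V_t=\Pi^c_{X_t}(V_{t-})\quad\text{whenever }t>0\text{ and }X_t\in\partial D
\end{equation}
(see Section 2 for details). For convex $D$, \eqref{eq} is the inclusion
$dV+\partial I_{\overline D}(X)\,dt\ni b\,dt+\sigma\,dW$. It is thus a
multivalued stochastic differential equation (MSDE) with jumps in which the
maximal monotone operator acts on the acceleration. Condition \eqref{law} is
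Newton's law of impact.

MSDEs of first order have a strong theory, developed by H. Tanaka \cite{ta}
for convex domains and by E. C\'epa \cite{ce} and A. R\u{a}\c{s}canu \cite{ra}
for maximal monotone operators. L. Maticiuc, A. R\u{a}\c{s}canu and
L. S\l omi\'nski \cite{mrs} extended it to equations with jumps governed by a
non-expansive projection, the elastic projections being their main
non-classical example. They obtained unique strong solutions and the
convergence in probability of Euler and Yosida type schemes, for every value
of the elasticity coefficient. It is natural to ask how much of this survives
for the mechanical system \eqref{eq}--\eqref{law}, which is not monotone in
phase space.

For deterministic forces solutions exist (M. Schatzman \cite{sc}, L. Paoli and
M. Schatzman \cite{ps}). They are unique for analytic data but need not be
unique for $C^\infty$ data; see P. Ballard \cite{ba} and the references there.
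J. Bertoin \cite{be1,be2} discovered that white noise restores uniqueness
\emph{in law} for $D=(0,\infty)$, $b=0$, $\sigma=1$, $c=0$, and E. Jacob
\cite{ja1,ja2} proved the same for $c>0$. For this model S.J. Cornell,
M.R. Swift and A.J. Bray \cite{csb} had found that impacts accumulate in
finite time (\emph{inelastic collapse}) when $c$ is below
\[
c_*=e^{-\pi/\sqrt3}=0.163\ldots
\]
Specular reflection, $c=1$, in smooth domains was studied by M. Bossy and
J.-F. Jabir \cite{bj}. Up to the collapse the motion is plainly a function of
the noise. To our knowledge it has not been decided, for any $c$, whether this
remains so afterwards, even on the half-line.

We settle this question for every $c\in(0,1]$, in any dimension. Let $\zeta$
be the first time at which the particle is on $\partial D$ with zero normal
velocity. Our main result, Theorem \ref{main}, says that the noise determines
the motion exactly up to $\zeta$: two copies of a solution which are
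conditionally independent given $W$ separate immediately after $\zeta$, almost
surely. It follows that for a non-grazing initial state strong existence and
pathwise uniqueness are each equivalent to $c\ge c_*$. For $c<c_*$ no
approximation scheme converges in probability to a solution, in contrast with
\cite{mrs}. The case $c=0$ is not covered and remains open.

The mechanism is as follows. If two particles driven by the same noise hit the
wall at times which differ by $g$, then during this gap the noise accelerates
one of them before its impact and the other after it. Their velocities end up
differing by an amount of order $\sqrt g$. So each impact takes the square
root of a small discrepancy, and a particle leaving a collapse makes
infinitely many impacts. Testing strong solvability with two slightly
decorrelated noises is an idea of B. Tsirelson \cite{ts}. Amplification along
successive reflections, there by a constant factor, was used by R.F. Bass and
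K. Burdzy \cite{bb} for obliquely reflected Brownian motion in a quadrant.

Section 2 reduces the motion near the boundary to the integrated Brownian
motion and collects estimates for the latter. In Section 3 we construct weak
solutions and decide when $\zeta$ is finite; the arguments there adapt those
of \cite{ps,csb,ja1}. Section 4 contains the instability estimate, the main
theorem and its consequences.

We write $\|x\|_T=\sup_{t\le T}|x_t|$ and equip spaces of c\`adl\`ag paths
with the Skorokhod topology $J_1$. Filtrations satisfy the usual conditions.
The letter $C$ denotes constants which may change from line to line.

\section{Preliminaries. Free flights}

The following hypotheses are in force throughout.
\begin{description}
\item[(H1)] $D\subset\R^d$ is a connected open set with nonempty $C^\infty$
boundary, and $0<c\le1$.
\item[(H2)] $\sigma:\R^d\to\R^d\otimes\R^d$ is bounded and $C^\infty$, and
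$\sigma(x)$ is invertible for every $x$. The function $b:\R^{2d}\to\R^d$ is
locally Lipschitz and has at most linear growth.
\end{description}
Neither convexity nor boundedness of $D$ is required. The initial state
satisfies $x\in D$, or $x\in\partial D$ and $\langle v,\n(x)\rangle\ge0$. The
\emph{grazing set} is
\[
\Gamma=\{(x,v):x\in\partial D,\ \langle v,\n(x)\rangle=0\}.
\]

\begin{definition}
A \emph{solution} consists of a stochastic basis
$(\Omega,\F,(\F_t),\PP)$, an $(\F_t)$-Wiener process $W$ and adapted
c\`adl\`ag processes $X,V,K$ such that $X_t\in\overline D$, $K$ is
nondecreasing, $K_0=0$, $dK$ is carried by $\{t:X_t\in\partial D\}$, and
\eqref{eq}, \eqref{law} hold. The solution is \emph{strong} if $(X,V)$ is
adapted to the completed filtration of $W$. We set
$\zeta=\inf\{t\ge0:(X_t,V_t)\in\Gamma\}$.
\end{definition}

Let $\phi\in C^\infty(\R^d)$ be positive in $D$, negative outside
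$\overline D$, and equal, in an open neighbourhood $\mathcal U$ of
$\partial D$, to the signed distance from $\partial D$ in the Riemannian
metric $(\sigma\sigma^{\top})^{-1}$. Put
\[
\alpha=\sigma^{\top}\nabla\phi,\qquad
h(x,v)=\langle\nabla^2\phi(x)v,v\rangle+\langle\nabla\phi(x),b(x,v)\rangle .
\]
Then $|\alpha|=1$ on $\mathcal U$ and $\nabla\phi=|\nabla\phi|\,\n$ on
$\partial D$. For a solution, the processes $Y=\phi(X)$ and
$U=\langle\nabla\phi(X),V\rangle$ satisfy
\begin{equation}\label{normal}
dY_t=U_t\,dt,\qquad
dU_t=\langle\alpha(X_t),dW_t\rangle+h(X_t,V_t)\,dt+dL_t,
\end{equation}
where $dL=|\nabla\phi(X)|\,dK$. If $t>0$ and $Y_t=0$, then $U_{t-}\le0$ and
$U_t=-cU_{t-}$. We call such a time $t$ an \emph{impact} of \emph{strength}
$U_t$ if $U_t>0$. A \emph{flight} is a maximal open interval on which $Y>0$.
Since $U$ is c\`adl\`ag, a bounded interval contains only finitely many
impacts of strength greater than a given positive number.

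Now let $m$ be a standard Brownian motion and let $z=(y,u)$, where $y>0$ or
$y=0<u$. The \emph{free flight} from $z$ is $u_t=u+m_t$,
$y_t=y+\int_0^tu_s\,ds$. Put
\[
\tau=\inf\{t>0:y_t=0\},\qquad \xi=-u_\tau,\qquad \|z\|=\max(y^{1/3},|u|).
\]
If $z$ is replaced by $(r^3y,ru)$, then $(\tau,\xi)$ is replaced in law by
$(r^2\tau,r\xi)$.

\begin{remark}\label{known}
(a) (McKean \cite{mk}, Goldman \cite{go}.) For $z=(0,1)$ we have
$\PP(\tau>t)\le Ct^{-1/4}$, and $\xi$ has the density
$\frac3{2\pi}s^{3/2}(1+s^3)^{-1}$, $s>0$. Hence $\E\log\xi=\pi/\sqrt3$ and
\[
\mu(\beta):=\E(c\xi)^\beta=\frac{c^\beta}{2\cos(\pi(\beta+1)/3)},
\qquad 0\le\beta<\tfrac12 .
\]
The function $\mu$ is strictly convex, $\mu(0)=1$, and, because $c>0$,
$\mu(\beta)\to\infty$ as $\beta\uparrow1/2$. So there is
$\beta_*\in[0,1/2)$ with $\mu(\beta_*)=1$ and $\mu>1$ on $(\beta_*,1/2)$.

(b) (Rice's formula, see \cite{aw}.) For every $z$ we have $\xi>0$ a.s.\ and
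\begin{equation}\label{rice}
\PP_z(\tau\in dt,\ \xi\in ds)\le s\,p_t\,dt\,ds,\qquad
p_t=\frac{\sqrt3}{\pi t^2}
\exp\Big(-\frac{6\,(y+t(u-s)/2)^2}{t^3}-\frac{(u+s)^2}{2t}\Big),
\end{equation}
$p_t$ being the density of $(y_t,u_t)$ at $(0,-s)$.
\end{remark}

\begin{lemma}\label{free}
There are $C,\kappa_0>0$ such that for every $z=(y,u)$:
\begin{enumerate}
\item[\rm(i)] $\PP_z(\tau>t)\le C(\|z\|^2/t)^{1/4}$, and for $u\le0$ one may
replace $\|z\|$ by $y^{1/3}$;
\item[\rm(ii)] $\tau$ has a density which is at most $Ct^{-3/2}(|u|+\sqrt t)$;
\item[\rm(iii)] $\PP_z(\xi\ge\kappa_0\|z\|)\ge1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $\tau$ is nondecreasing in $y$ and $u$, by scaling it is enough to
treat $z=(1,1)$. With positive probability the flight from $(0,1)$ lasts until
time $1$ and is then in $\{y\ge1,u\ge1\}$. Therefore
$\PP_{(1,1)}(\tau>t)\le C\PP_{(0,1)}(\tau>t)$.

(ii) Drop the first term of the exponent in \eqref{rice} and integrate in $s$.

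(iii) Let $\|z\|=1$ and $s\le1/2$. For $t\le1/2$ the exponent in \eqref{rice}
is at most $-1/(8t)$. Hence $\int_0^\infty p_t\,dt\le C$ and
$\PP_z(\xi\le\kappa)\le C\kappa^2$ for $\kappa\le1/2$.
\end{proof}

The \emph{model process} driven by $m$ performs a free flight, restarts from
$(0,c\xi)$, and so on. If its first impact has strength $r_0$, the later
strengths are $r_j=r_0\prod_{i\le j}c\xi_i$ and the flights last
$r_{j-1}^2\tau_j$, where $(\tau_j,\xi_j)$ are independent copies of
$(\tau,\xi)$ for $z=(0,1)$. We say that it \emph{collapses} if the sum of
these durations is finite.

\begin{lemma}\label{model}
The model process collapses a.s.\ if $c<c_*$, and a.s.\ does not collapse if
$c\ge c_*$.
\end{lemma}
\begin{proof}
The random walk $\log r_j$ has mean increment $\log(c/c_*)$. If $c<c_*$, then
$r_j$ decays exponentially while $j^{-1}\log^+\tau_j\to0$. If $c\ge c_*$, then
$r_j\ge r_0$ infinitely often, and by the conditional Borel--Cantelli lemma
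$r_j^2\tau_{j+1}\ge r_0^2$ infinitely often.
\end{proof}

\begin{remark}\label{girs}
Let $\K\subset\mathcal U\times\R^d$ be compact and let $\rho\le S$ be bounded
stopping times with $(X_t,V_t)\in\K$ for $t\in[\rho,S)$. By Girsanov's theorem
there is a probability $\Q\sim\PP$ under which
\[
W^{\Q}_t=W_t+\int_0^t\mathbf 1_{(\rho,S]}(s)\,h(X_s,V_s)\,\alpha(X_s)\,ds
\]
is a Wiener process. Let $M=\int\langle\hat\alpha,dW^{\Q}\rangle$, where
$\hat\alpha=\alpha(X)$ on $(\rho,S]$ and $\hat\alpha$ is a fixed unit vector
elsewhere. Then $M$ is a $\Q$-Brownian motion on $\R^+$, and $dU=dM+dL$ on
$(\rho,S]$. Consequently, from any stopping time in $[\rho,S)$ at which
$(Y,U)\ne(0,0)$, the pair $(Y,U)$ follows the model process driven by $M$,
until $S$ or until that process collapses.
\end{remark}

\section{Existence of solutions. The motion before collapse}

\begin{theorem}\label{weak}
Assume (H1), (H2). Then \eqref{eq}--\eqref{law} has a solution.
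\end{theorem}
\begin{proof}
{\it Step 1.} For $\epsilon\in(0,1)$ modify \eqref{law} so that the normal
velocity after hitting $\partial D$ is
$\max(-c\langle V_{t-},\n\rangle,\epsilon)$. If $(x,v)\in\Gamma$, replace $v$
by $v+\epsilon\n(x)$. Solve flight by flight, and let $S_R$ be the first time
when $|X^\epsilon|+|V^\epsilon|\ge R$. By \eqref{normal},
$\E K^\epsilon_{T\wedge S_R}\le C_R$. Each hit increases $K^\epsilon$ by at
least $\epsilon$, so hits do not accumulate before $T\wedge S_R$. Each hit
increases $|V^\epsilon|^2$ by at most
$\epsilon^2\le\epsilon\Delta K^\epsilon$. It\^o's formula and Gronwall's lemma
give
\[
\E\sup_{t\le T\wedge S_R}\big(|X^\epsilon_t|^2+|V^\epsilon_t|^2\big)
\le C(1+\epsilon C_R),
\]
with $C$ independent of $R$. Stop the processes at $S_{R(\epsilon)}$, where
$R(\epsilon)\to\infty$ slowly enough. Then $S_{R(\epsilon)}\to\infty$ in
probability, and $\|V^\epsilon\|_T$, $K^\epsilon_T$ are bounded in probability
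as $\epsilon\to0$.

Let $I^\epsilon=\int b(X^\epsilon,V^\epsilon)\,ds+\int\sigma(X^\epsilon)\,dW$.
The family $(X^\epsilon,I^\epsilon,W,dK^\epsilon)$ is tight for locally
uniform convergence of the first three components and vague convergence of the
last. By the Skorokhod representation theorem we may assume that a subsequence
converges a.s.\ to $(X,I,W,dK)$. The measure $dK$ is carried by
$\{X\in\partial D\}$. At the continuity points of $K$,
\[
V^\epsilon_t\longrightarrow V_t:=v+I_t+\int_{[0,t]}\n(X_s)\,dK_s .
\]
Hence $X=x+\int V\,ds$, and the usual martingale argument gives
$I=\int b(X,V)\,ds+\int\sigma(X)\,dW$.

{\it Step 2.} It remains to check \eqref{law}. Let $t>0$, $Y_t=0$ and
$U_{t-}=-s\le0$. Take continuity points $t_1<t<t_2$ of $K$. An integration by
parts shows that the oscillation $\omega$ of $U^\epsilon-L^\epsilon$ on
$[t_1,t_2]$ tends to $0$ with $t_2-t_1$, uniformly along the subsequence.

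If $s=0$, the incoming speeds in $[t_1,t_2]$ are at most
$|U^\epsilon_{t_1}|+\omega$. As $c\le1$, we get
$|U^\epsilon|\le|U^\epsilon_{t_1}|+2\omega+C\epsilon$ there, so $U_t=0$. If
$s>0$, then after its first hit in $[t_1,t_2]$ the process $U^\epsilon$ stays
close to $cs>0$, and there is no second hit. So $U_t\in\{-s,cs\}$, and
$U_t\ge0$ because $Y\ge0$. The same reasoning on $[0,t_2]$ shows that $dK$
does not charge $0$.
\end{proof}

\begin{theorem}\label{before}
Assume (H1), (H2).
\begin{enumerate}
\item[\rm(i)] If $c\ge c_*$ and $(x,v)\notin\Gamma$, then $\zeta=\infty$
a.s., every solution is strong, and pathwise uniqueness holds.
\item[\rm(ii)] If $c<c_*$ or $(x,v)\in\Gamma$, then $\PP(\zeta<T)>0$ for every
solution and every $T>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
At a limit point $t$ of impacts we have $Y_t=U_t=0$. So before $\zeta$ the
boundary is visited only at isolated impacts. On $[0,\zeta)$ every solution is
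therefore obtained by solving an unconstrained equation with locally Lipschitz
coefficients between impacts and applying \eqref{law} at each impact. This
determines $\zeta$, and $(X,V)$ on $[0,\zeta)$, as non-anticipating
functionals of $W$.

(i) On $\{\zeta<\infty\}$ there are a rational $s<\zeta$ with $Y_s>0$, and a
set $\K$ from a fixed countable family of compact subsets of
$\mathcal U\times\R^d$, such that $(X,V)\in\K$ on $[s,\zeta)$. By Remark
\ref{girs}, the model process started at time $s$ then either collapses or
hits $0$ with zero speed. Both events are null, by Lemma \ref{model} and
Remark \ref{known}(b).

(ii) We may assume that $c<c_*$ and $(x,v)\notin\Gamma$. Fix
$x_0\in\partial D$ and $\ell>0$ with $\overline B(x_0,2\ell)\subset\mathcal U$,
and let $\K=\overline B(x_0,2\ell)\times\overline B(0,2)$. There is a $C^2$
curve with initial position and velocity $(x,v)$ which lies in $D$ on
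$(0,T/2)$ and then crosses $\partial D$ at $x_0$, perpendicularly and as
slowly as we like. Let $\kappa>0$. By the support theorem, with positive
probability there is a first impact $\rho<3T/4$, of strength at most $\kappa$,
with $|X_\rho-x_0|\le\ell$ and $|V_\rho|\le1$.

On this event apply Remark \ref{girs} from $\rho$ until the exit from $\K$, or
until $T$. The drift under $\Q$ is bounded, and $|V|$ does not increase at
impacts. So there is $s_0<T/4$, independent of $\kappa$, such that $(X,V)$
leaves $\K$ before $(\rho+s_0)\wedge\zeta$ with conditional probability at
most $1/4$. By Lemma \ref{model} and scaling, for small $\kappa$ the model
process collapses within time $s_0$ with probability at least $3/4$. Hence
$\Q(\zeta<T)>0$.
\end{proof}

\section{Instability after collapse}

Fix a solution, a time $T>0$, a compact set $G\subset\mathcal U$ and $R>0$.
Let $\K=G\times\overline B(0,R)$ and
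\[
A=\{\zeta<T,\ (X_\zeta,V_\zeta)\in\operatorname{Int}\K\}.
\]
On $A$ put $S=T\wedge\inf\{t>\zeta:(X_t,V_t)\notin\K\}$, so that $S>\zeta$. We
apply Remark \ref{girs} with $\rho=\zeta$ on $A$, and $\rho=S=T$ off $A$. All
impacts and flights below are considered on $A$ only. Until the end of the
proof of Theorem \ref{main}, $\E$ is the expectation under $\Q$.

For an impact $t\in(\zeta,S)$ of strength $r$, let $t^+<t^{++}$ be the next
two impacts of the model process driven by $M$ from time $t$, and let
$r^+,r^{++}$ be their strengths. They are impacts of the solution as long as
they precede $S$. For $\lambda\in(0,1)$ let $T_\lambda>\zeta$ be the first
impact after $\zeta$ of strength at least $\lambda$. Let
$S_\lambda=T_\lambda\wedge S$, and let $\I_\lambda$ be the set of impacts in
$(\zeta,S_\lambda)$. This set is exhausted by a sequence of stopping times
with disjoint graphs, so in sums over $\I_\lambda$ we may condition each term
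on $\F_t$.

\begin{lemma}\label{sum}
For $\beta\in(\beta_*,1/2)$ there is $C=C(\beta,c)$ such that
$\E\sum_{t\in\I_\lambda}U_t^\beta\le C\lambda^\beta$.
\end{lemma}
\begin{proof}
As $\mu(\beta)>1$, there are $\Lambda>1$ and $\theta>0$ with
$\E(c\xi\wedge\Lambda)^\beta=1+\theta$. For $\kappa<\lambda$ let
$\psi(r)=((r\wedge\Lambda\lambda)^\beta-\kappa^\beta)^+$. If $t\in\I_\lambda$
has strength $r\ge\kappa$, then
\[
\E[\psi(r^+)\mid\F_t]\ge(1+\theta)r^\beta-\kappa^\beta=\psi(r)+\theta r^\beta .
\]
List these impacts in increasing order. For each of them except the last,
either $\psi(r^+)=0$ or $t^+$ is the next one on the list. Hence every partial
sum of the differences $\psi(r^+)-\psi(r)$ is at most
$(\Lambda\lambda)^\beta$. Taking expectations, we get
$\theta\,\E\sum_{t\in\I_\lambda}U_t^\beta\mathbf 1_{\{U_t\ge\kappa\}}
\le(\Lambda\lambda)^\beta$. Let $\kappa\to0$.
\end{proof}

\begin{lemma}\label{orphan}
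Almost surely, every flight whose left endpoint lies in $[\zeta,S_\lambda)$
starts with an impact. Moreover, $T_\lambda\downarrow\zeta$ a.s.\ on $A$ as
$\lambda\downarrow0$.
\end{lemma}
\begin{proof}
Call a flight exceptional if $U=0$ at its left endpoint. In each exceptional
flight after $\zeta$ mark the first time, if there is one, at which
$\|(Y,U)\|=\kappa$. The marks are stopping times; let $N_\kappa$ be the number
of those preceding $S_\lambda$. By Lemma \ref{free}(iii), the free flight from
a mark ends with speed at least $\kappa_0\kappa$ with conditional probability
at least $1/2$. Apart from at most one flight unfinished at $S_\lambda$, this
produces an impact in $\I_\lambda$ of strength at least $c\kappa_0\kappa$. So
Lemma \ref{sum}, with some $\beta<1/2$, gives
$\E N_\kappa\le C\kappa^{-\beta}$.

By Lemma \ref{free}(i), the probability that the free flight from one of these
marks lasts longer than $s$ is at most $Cs^{-1/4}\kappa^{1/2-\beta}$. This
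tends to $0$ with $\kappa$. But an exceptional flight starting before
$S_\lambda$ provides such a mark for some $s>0$ and all small $\kappa$. The
first assertion follows from Fatou's lemma.

If $Y$ vanished on a subinterval of $(\zeta,S)$, then $M$ would have finite
variation there. Hence flights, and therefore impacts, occur arbitrarily soon
after $\zeta$. This proves the second assertion.
\end{proof}

We now introduce a second solution. Choose a measurable map $F$ such that, for
$\vartheta$ uniform on $[0,1]$, the law of $F(w,\vartheta)$ is a regular
conditional $\PP$-law of $(X,V)$ given $W=w$. Enlarge the probability space by
such a variable $\vartheta$ and a Wiener process $\widetilde W$, independent
of each other and of everything else. For $\epsilon\in[0,1)$ set
\[
W^\epsilon=\sqrt{1-\epsilon^2}\,W+\epsilon\widetilde W,\qquad
(X^\epsilon,V^\epsilon)=F(W^\epsilon,\vartheta).
\]
The conditional law of $(X,V)$ on $[0,t]$ given $W$ depends only on $W$ up to
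time $t$. Hence, as in the argument of Yamada and Watanabe \cite{yw},
$(W,\widetilde W)$ is a Wiener process for the filtration generated by
$(\F_t)$, $\widetilde W$ and $(X^\epsilon,V^\epsilon)$, and
$(X^\epsilon,V^\epsilon)$ is a solution driven by $W^\epsilon$. We denote this
filtration again by $(\F_t)$ and keep the same density for $\Q$. The pair
$(X^0,V^0)$ is a copy of $(X,V)$, conditionally independent of it given $W$.
The $\PP$-law of $(W^\epsilon,\vartheta)$ does not depend on $\epsilon$, so
Lusin's theorem gives
\begin{equation}\label{lusin}
(X^\epsilon,V^\epsilon)\longrightarrow(X^0,V^0)
\quad\text{in probability as }\epsilon\to0 .
\end{equation}

Fix $\epsilon>0$ and write $X',V',Y',U',L'$ for the processes associated with
$(X^\epsilon,V^\epsilon)$. Take a compact $G'\subset\mathcal U$ with
$G\subset\operatorname{Int}G'$, take $R'>0$, and put
\[
S'=S\wedge\inf\{t\ge\zeta:(X'_t,V'_t)\notin G'\times\overline B(0,R')\}.
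\]
For $t\in[\zeta,S')$ define unit vectors in $\R^{2d}$ and their distance by
\[
a_t=(\alpha(X_t),0),\qquad
a'_t=\big(\sqrt{1-\epsilon^2}\,\alpha(X'_t),\ \epsilon\,\alpha(X'_t)\big),
\qquad \eta_t=|a_t-a'_t|\ge\epsilon .
\]
With the $\Q$-Wiener process $\mathbf W=(W^{\Q},\widetilde W)$ we have on
$(\zeta,S')$
\begin{equation}\label{two}
dU=\langle a,d\mathbf W\rangle+dL,\qquad
dU'=\langle a',d\mathbf W\rangle+h'\,dt+dL' .
\end{equation}
Here $h'$ is bounded and $a,a'$ are Lipschitz in time, with constants
independent of $\epsilon$.

Let $k$ be a large integer, to be fixed below, and let
\[
\delta(r)=r^{1/10},\qquad q(r)=\delta(r)^{1/k}.
\]
For an impact $t$ of strength $r$ put $\hat t=t+q(r)r^2$.

\begin{definition}
An impact $t\in(\zeta,S)$ of strength $r$ is \emph{matched} if $\hat t<S'$ and
\[
|Y_{\hat t}-Y'_{\hat t}|\le\delta(r)r^3,\qquad
|U_{\hat t}-U'_{\hat t}|\le\delta(r)r,\qquad \eta_{\hat t}\le\delta(r).
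\]
It is \emph{critical} if it is not matched, $t^+<S$, and $t^+$ is matched. We
set
\[
B_t=\{t\text{ is critical}\}\cup\{t^+\le\hat t\,\}\cup
\{t^{++}\le\widehat{t^+}\}\in\F_{t^{++}} .
\]
\end{definition}

The next estimate is the key to the paper. It says that a discrepancy is
unlikely to disappear at an impact.

\begin{proposition}\label{key}
There are $k$ and $C,\bar r>0$, independent of $\epsilon$, with the following
property. If a stopping time $t$ is an impact in $(\zeta,S)$ of strength
$r\le\bar r$, then $\Q(B_t\mid\F_t)\le Cq(r)^{1/4}$.
\end{proposition}
\begin{proof}
Write $\delta=\delta(r)$ and $q=q(r)$, so that $r=\delta^{10}$ and
$\delta=q^k$. The symbol $\Os(x)$ stands for a quantity of modulus at most
$Cq^{-C}x$, where $C$ does not depend on $k$, $r$ or $\epsilon$. We take $k$
large and then $\bar r$ small. Then $\Os(\delta^p)$ is smaller than the fixed
powers of $q$, and the lower powers of $\delta$, with which it is compared
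below.

Move the time origin to $t$ and measure time, velocity and position in units
$r^2$, $r$ and $r^3$. Denote the rescaled $Y,U,Y',U',M,\mathbf W,S'$ by
$y,u,y',u',m,\mathbf w,s'$, with $m_0=0$, and the rescaled filtration by
$(\mathcal G_s)$. Then $\hat t$ becomes $q$. Let $(\tau,\xi)$ belong to the
free flight from $(0,1)$ driven by $m$. Thus $t^+$ becomes $\tau$, and
$\widehat{t^+}$ becomes $\hat\tau=\tau+q(r^+)(c\xi)^2$. Define the incoming
and outgoing branches by
\[
u^-_s=1+m_s,\quad y^-_s=\int_0^su^-,\qquad
u^+_s=c\xi+m_s-m_\tau,\quad y^+_s=\int_\tau^su^+ .
\]

{\it Step 1. A regular event.} Consider the conditions
\begin{enumerate}
\item[(R1)] $u^-\ge1/2$ on $[0,2q]$, \ $\tau\le1/q$, \ $q\le\xi\le1/q$;
\item[(R2)] $u^+\ge c\xi/2$ on $[\tau,\hat\tau]$;
\item[(R3)] $y^-\ge q^9$ on $[q,\tau-q^5]$.
\end{enumerate}
They all hold outside an event of probability $Cq^{1/4}$. For (R1) use Remark
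\ref{known}(a). For (R2) use the Markov property at $\tau$, noting that
$q(r^+)\le q^{1/2}$ under (R1). For (R3), observe that $u^-\le0$ at the first
time after $q$ when $y^-=q^9$, and apply Lemma \ref{free}(i). Under (R1) and
(R2) we have $t^+>\hat t$, $t^{++}>\widehat{t^+}$ and
$c^3q^4\le\hat\tau-\tau<\hat\tau\le q^{-3}$. So it remains to estimate the
probability that $t$ is critical.

Let $\eta=\eta_{\hat t}$. Under (R1), $t^+$ can be matched only if $q<s'$ and
$\eta\le\delta/q$. Indeed, $\delta(r^+)\le\delta q^{-1/10}$, and $\eta$
changes by at most $Cr^2q^{-3}$ up to the time $s'\wedge q^{-3}$. Put
$\Delta_1=y'_q-y_q$ and $\Delta_2=u'_q-u_q$. As $t$ is to be unmatched, we may
work on the $\mathcal G_q$-measurable event
\begin{equation}\label{unm}
q<s',\qquad \eta\le\delta/q,\qquad \max(|\Delta_1|,|\Delta_2|,\eta)>\delta .
\end{equation}

At time $\hat t$ write $a'=(1-\eta^2/2)a+\tilde\eta\,\nu$, where $\nu$ is a
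unit vector orthogonal to $a$ and $\eta/2\le\tilde\eta\le\eta$. Extend $\nu$
to a predictable process of unit vectors orthogonal to the integrand of $m$.
By projecting and normalizing, we can arrange that it changes by at most
$Cr^2q^{-3}$ on $[q,s'\wedge q^{-3})$. Let
$\bar m_s=\int_q^s\langle\nu,d\mathbf w\rangle$ for $s\ge q$. Then
$(m-m_q,\bar m)$ is a planar Brownian motion after time $q$, independent of
$\mathcal G_q$.

Let $m'$ be the rescaled process $U'-L'$ and let
$e_s=(m'_s-m'_q)-(m_s-m_q)$. By \eqref{two} and Doob's inequality, the process
$e-\tilde\eta\bar m+\frac12\eta^2(m-m_q)$ has a supremum on
$[q,s'\wedge q^{-3})$ whose second moment is at most $Cr^2q^{-6}$. Hence,
outside a further event of probability $Cq$,
\begin{enumerate}
\item[(R4)] $m$ and $\bar m$ are H\"older of order $0.49$, with constant
$1/q$, up to time $q^{-3}$;
\item[(R5)] $e_s=\tilde\eta\,\bar m_s+\Os(\delta^2)$, and so
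$e_s=\Os(\delta)$, for $q\le s<s'\wedge q^{-3}$.
\end{enumerate}
Let $\mathcal R$ be the event that \eqref{unm} and (R1)--(R5) hold. On
$\mathcal R$, by (R1) and (R4),
\begin{equation}\label{slopes}
u^-_s\le-\xi/2\quad\text{and}\quad u^+_s\ge c\xi/2
\qquad\text{for }|s-\tau|\le q^5 .
\end{equation}

{\it Step 2. The second particle makes exactly one impact.} Suppose that
$\mathcal R$ occurs and $t$ is critical. Then $\hat\tau<s'$, and at time
$\hat\tau$ both $y'-y^+$ and $u'-u^+$ are $\Os(\delta)$. By (R5) they remain
$\Os(\delta)$ when we go backwards in time, as long as $y'$ has no zero. On
$[\tau-q^5,\hat\tau]$ the function $y^+$ has slope at least $cq/2$ and
vanishes at $\tau$. Since $y'\ge0$, it follows that $y'$ has a last zero
$\tau'$ in this interval, and that
\begin{equation}\label{gap}
\tau'-\tau=\Os(\delta),\qquad \tau'<\hat\tau .
\end{equation}
By (R4), $u'_{\tau'}=c\xi+\Os(\delta^{0.49})$. The impact law, with $c>0$,
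gives $u'_{\tau'-}=-\xi+\Os(\delta^{0.49})<0$. In particular $y'>0$ just
before $\tau'$. Going further backwards, as long as $y'$ has no zero we have
\begin{equation}\label{back}
y'-y^-=\Os(\delta^{0.49}),\qquad u'-u^-=\Os(\delta^{0.49}).
\end{equation}
Suppose $y'$ had a zero in $[q,\tau')$, and let $s_0$ be the last one. If
$s_0\ge\tau-q^5$, then $u'<0$ on $(s_0,\tau')$ by \eqref{slopes} and
\eqref{back}, which is impossible. If $s_0<\tau-q^5$, then \eqref{back}
contradicts (R3). Thus $\tau'$ is the only zero of $y'$ in $[q,\hat\tau]$.
Moreover, $\Delta_2=\Os(\delta^{0.49})$ and
\[
y'_s-y^-_s=\Delta_1+\Delta_2(s-q)+\int_q^se,\qquad q\le s\le\tau' .
\]
Let $\rho=\tau\wedge\tau'$ and $H=|y'_\rho-y_\rho|$. From the last formula,
\eqref{gap} and (R5),
\begin{equation}\label{height}
H=|\Xi|+\Os(\delta^{1.49}),\qquad\text{where}\quad
\Xi=\Delta_1+\Delta_2(\tau-q)+\tilde\eta\int_q^\tau\bar m_s\,ds .
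\end{equation}

{\it Step 3. The two impacts are not too close.} We claim that
\begin{equation}\label{anti}
\Q\big(\mathcal R\cap\{|\Xi|\le\delta^{1.2}\}\mid\mathcal G_q\big)
=\Os(\delta^{0.1}).
\end{equation}
Let first $\eta\ge\delta^{1.1}$. Given $\mathcal G_q$ and $m$, the variable
$\Xi$ is Gaussian with variance $\tilde\eta^2(\tau-q)^3/3$. As $\tau\ge2q$ on
$\mathcal R$, \eqref{anti} follows.

Let now $\eta<\delta^{1.1}$. On the event in \eqref{anti} we have
$\Delta_1+\Delta_2(\tau-q)=\Os(\delta^{1.1})$, while
$\max(|\Delta_1|,|\Delta_2|)>\delta$ and $\tau\le1/q$. This forces
$|\Delta_2|\ge q\delta/2$. Hence $\tau$ lies in a $\mathcal G_q$-measurable
interval of length $\Os(\delta^{0.1})$. On $\mathcal R$ we have $\tau-q\ge q$
and $u^-_q=\Os(1)$, so \eqref{anti} follows from Lemma \ref{free}(ii).

{\it Step 4. The square root.} Suppose that $\mathcal R$ occurs, $t$ is
critical and $|\Xi|>\delta^{1.2}$. By \eqref{height}, $H\ge\delta^{1.2}/2$. At
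time $\rho$ one particle has just rebounded, with a velocity which we call
$v_0$. The other is at height $H$ with velocity $-v_1$, where
$q/2\le v_1\le2/q$. It reaches the wall at $\rho^*=\tau\vee\tau'$. Put
$g=H/v_1\ge q\delta^{1.2}/4$. On $[\rho,\rho^*]$, an interval of length
$\Os(\delta)$, the velocity of that particle is $-v_1+\Os(\delta^{0.49})$.
Therefore $\rho^*=\rho+g+\Os(\delta^{1.49})$, and by (R4)
\begin{equation}\label{Z}
Z:=m_{\rho^*}-m_\rho=m_{\rho+g}-m_\rho+\Os(\delta^{0.73}).
\end{equation}
By (R5), just after the second impact the two velocities are
$v_0+Z+\Os(\delta)$ and $c(v_1-Z)+\Os(\delta)$. Neither particle has another
impact up to time $\hat\tau$, and then their velocities differ by
$\Os(\delta)$. Hence $v_0-cv_1+(1+c)Z=\Os(\delta)$, and by \eqref{Z}
\begin{equation}\label{root}
v_0-cv_1+(1+c)(m_{\rho+g}-m_\rho)=\Os(\delta^{0.73}).
\end{equation}
By Step 2, $\rho$ coincides on our event with the stopping time
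$\inf\{s\ge q:y_sy'_s=0\}\wedge s'$. The quantities $v_0,v_1,g$ are determined
by the two states at that time. Given $\mathcal G_\rho$, the increment in
\eqref{root} is Gaussian with variance $g$. So on $\{g\ge q\delta^{1.2}/4\}$
the relation \eqref{root} has conditional probability
$\Os(\delta^{0.73-0.6})$.

Altogether $\Q(B_t\mid\F_t)\le Cq^{1/4}+\Os(\delta^{0.1})$, which proves the
proposition.
\end{proof}

We are ready for the main result.

\begin{theorem}\label{main}
Assume (H1), (H2). Let $(X,V)$ be any solution of \eqref{eq}--\eqref{law} and
let $(X^0,V^0)$ be a copy of it which is conditionally independent of it given
$W$. Then for every $T>0$,
\[
\PP\big(\zeta<T\ \text{ and }\ X_t=X^0_t\ \text{for all }t\le T\big)=0 .
\]
Equivalently, the conditional law of $X|_{[0,T]}$ given $W$ a.s.\ has no atom
among the paths with $\zeta<T$.
\end{theorem}
\begin{proof}
The event $\{\zeta<T\}$ is a countable union of events $A$ of the above form.
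It is therefore enough to show that
$A_0=A\cap\{X=X^0\text{ on }[0,T]\}$ is $\Q$-null.

{\it Step 1.} We prove that there are $C,\gamma>0$, independent of $\epsilon$
and $\lambda$, such that for $\lambda\le\bar r$,
\begin{equation}\label{few}
\Q(T_\lambda<S\text{ and }T_\lambda\text{ is matched})\le C\lambda^\gamma .
\end{equation}
Every impact ends a flight. On $\{T_\lambda<S\}$, Lemma \ref{orphan} thus
gives an infinite sequence $T_\lambda=t_0>t_1>t_2>\cdots$ with
$t_j\in\I_\lambda$ and $t_j^+=t_{j-1}$ for $j\ge1$. Their strengths tend to
$0$. Since $\eta\ge\epsilon$, the impact $t_j$ is unmatched for large $j$. So
if $T_\lambda$ is matched, some $t_j$ is critical. Consequently the left side
of \eqref{few} is at most
\[
\E\sum_{t\in\I_\lambda}\mathbf 1_{B_t}\mathbf 1_{E_t},
\]
where $E_t$ is the event that the model process started at $t$ has an impact
of strength at least $\lambda$.

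Along the model process the strengths raised to the power $\beta_*$ form a
martingale. The maximal inequality gives
\[
\Q(E_t\mid\F_{t^{++}})\le(r^+/\lambda)^{\beta_*}+(r^{++}/\lambda)^{\beta_*}.
\]
The ratios $r^+/r$ and $r^{++}/r$ have finite moments of some order greater
than $\beta_*$. Recall that $B_t\in\F_{t^{++}}$ and that $q(r)$ is a positive
power of $r$. By Proposition \ref{key} and H\"older's inequality, there is
$\gamma\in(0,1/2-\beta_*)$ such that
\[
\Q(B_t\cap E_t\mid\F_t)\le C\lambda^{-\beta_*}r^{\beta_*+\gamma}.
\]
Now \eqref{few} follows from Lemma \ref{sum} with $\beta=\beta_*+\gamma$.

{\it Step 2.} Let $A_\lambda$ be the part of $A$ on which
$\widehat{T_\lambda}<S$ and $Y>0$ on $(T_\lambda,\widehat{T_\lambda}]$. By
Lemma \ref{orphan} and right continuity, $T_\lambda\to\zeta$ and
$U_{T_\lambda}\to0$ on $A$ as $\lambda\to0$. The free flight after an impact
of strength $r$ is shorter than $q(r)r^2$ with a probability which tends to
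$0$ with $r$. Hence $\Q(A\setminus A_\lambda)\to0$.

Fix $\lambda$ and consider the event
$A_0\cap A_\lambda\cap\{\|V^0\|_{T+1}<R'\}$. On it, $V=V^0$ on $[0,T)$, and
$\widehat{T_\lambda}$ is a continuity point of $V$. By \eqref{lusin}, as
$\epsilon\to0$, we have $S'=S$ on this event outside a set of vanishing
probability. Also $Y-Y'$, $U-U'$ and $\eta$, evaluated at
$\widehat{T_\lambda}$, tend to $0$ in probability on it. So $T_\lambda$ is
matched there, again outside a set of vanishing probability. By \eqref{few},
\[
\Q\big(A_0\cap A_\lambda\cap\{\|V^0\|_{T+1}<R'\}\big)\le C\lambda^\gamma .
\]
Letting $\lambda\to0$ and then $R'\to\infty$, we get $\Q(A_0)=0$.
\end{proof}

\begin{corollary}\label{threshold}
Assume (H1), (H2). For the problem \eqref{eq}--\eqref{law} the following are
equivalent:
\begin{enumerate}
\item[\rm(i)] there exists a strong solution;
\item[\rm(ii)] pathwise uniqueness holds;
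\item[\rm(iii)] $c\ge e^{-\pi/\sqrt3}$ and $(x,v)\notin\Gamma$.
\end{enumerate}
If (iii) fails, then (i) and (ii) fail on every interval $[0,T]$, $T>0$.
\end{corollary}
\begin{proof}
By Theorems \ref{weak} and \ref{before}(i), (iii) implies (i) and (ii).
Suppose (iii) fails, and take any solution. By Theorems \ref{before}(ii) and
\ref{main}, $\PP(\|X-X^0\|_T>0)>0$ for every $T>0$. The processes $X$ and
$X^0$ are solutions on the same basis with the same $W$, so (ii) fails. If
$X|_{[0,T]}$ were a function of $W$, it would equal $X^0|_{[0,T]}$. So (i)
fails too.
\end{proof}

\begin{corollary}\label{schemes}
Assume (H1), (H2), and let $c<c_*$ or $(x,v)\in\Gamma$. For every solution and
every $T>0$ there is $\epsilon_0>0$ such that
\[
\E_{\PP}\big(\|X-\bar X\|_T\wedge1\big)\ge\epsilon_0
\]
for every c\`adl\`ag process $\bar X$ measurable with respect to $W$. In
particular, no time-stepping or penalization scheme driven by $W$ converges in
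probability on $[0,T]$ to a solution.
\end{corollary}
\begin{proof}
The pairs $(X,\bar X)$ and $(X^0,\bar X)$ have the same law. By the triangle
inequality we may take
$\epsilon_0=\frac12\E_{\PP}(\|X-X^0\|_T\wedge1)>0$.
\end{proof}

\begin{remark}
(a) For $D=(0,\infty)$, $b=0$, $\sigma=1$ and $0<c<c_*$ we have $\zeta<\infty$
a.s., by Lemma \ref{model}. Theorem \ref{main} then shows that almost every
Brownian path drives uncountably many motions from the same initial state,
although the solution is unique in law \cite{ja2}.

(b) The assumption $c>0$ is essential to our proof. It gives $\beta_*<1/2$,
and hence Lemma \ref{orphan}, and it allows us to invert an impact in Step 2
of Proposition \ref{key}. For $c=0$ every flight after the first visit to the
boundary starts in $\Gamma$. We do not know whether the solution constructed
by Bertoin \cite{be2} in that case is strong.
\end{remark}

\end{document}
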